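\documentclass{amsbook}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[chapter]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Ber}{\operatorname{Ber}}
\newcommand{\dd}{\mathsf{d}}

\begin{document}

\frontmatter
\title{The moduli space of $N=1$ super-Riemann surfaces and the vanishing of the chiral superstring vacuum amplitude}
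\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{center}{\bf Abstract}\end{center}

We prove, in every genus $g\geq 3$, that the chiral vacuum amplitude of the ten-dimensional superstring vanishes after summation over even spin structures. The amplitude is the super Mumford form times the exponential of the super period matrix paired with the loop momenta. We show that its sum is the total derivative of a form with polynomial dependence on the momenta, near every point of Teichm\"uller space. For $g\leq 11$ it follows that the direct image of the super Mumford form under the super period map sums to zero, and that the even spin structures contribute exactly zero to the vacuum amplitude for every smooth cutoff in the period matrix. To prove this, we sew superspheres with one tube into a curve at the zeros of an abelian differential, and we compute the super Mumford form exactly in the resulting coordinates. In these coordinates the sum vanishes pointwise by Riemann's theta identities. We then remove the dependence on the differential by studying a complete intersection of quadrics.

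\mainmatter

\chapter{Introduction}

In this paper, we use the sewing of $N=1$ super-Riemann surfaces to prove that the chiral superstring vacuum amplitude vanishes in all genera $g\geq3$.

In superstring theory, an interaction is represented by a super-Riemann surface, and its amplitude is an integral over the moduli space of such surfaces. In \cite{B}, Barron develops the genus-zero part of this geometry, namely superspheres with tubes and their sewing, with the higher-genus theory as one of the motivations. The first quantity to compute in higher genus is the vacuum amplitude, or cosmological constant. Space-time supersymmetry predicts that it is zero. This symmetry is not visible on any one super-Riemann surface. It appears only after a sum over spin structures.

In genus one the vanishing is Jacobi's quartic identity. In genus two it is a result of D'Hoker and Phong \cite{DP2}, who integrate out the odd moduli at fixed super period matrix (see also \cite{W2}, \cite{FKP3}). Their method uses a holomorphic projection of supermoduli space onto its reduced space. No such projection exists for $g\geq5$ by Donagi and Witten \cite{DW}, nor for any $g\geq3$ by Corr\^ea, Donagi and Noja \cite{CDN}. A statement in higher genus must therefore be independent of local projections.

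Let $T$ be the Teichm\"uller space of genus $g$, with period matrix $\Omega$. For each even spin structure $\delta$, let $\fS_\delta$ be the super Teichm\"uller space over $T$. Let $\hat\Omega_\delta$ be its super period matrix, and let $\Psi_\delta$ be the super Mumford form, normalized by the $\fa$-cycles. Both are defined where the theta constant of $\delta$ is nonzero. A system of \emph{loop momenta} is a $g$-tuple $p=(p_1,\dots,p_g)$ of vectors in $\C^{10}$. Using a nondegenerate symmetric form on $\C^{10}$, set
\[
\varphi(\Omega,p)=\pi i\sum_{j,k}(p_j\cdot p_k)\,\Omega_{jk},\qquad
\Phi_\delta=\Psi_\delta\,e^{\varphi(\hat\Omega_\delta,p)} .
\]
This section $\Phi_\delta$ of the Berezinian of $\fS_\delta$ is the \emph{chiral amplitude} of \cite{DP1}. It extends holomorphically to all of $\fS_\delta$ (Proposition \ref{regular}). Our main result is the following.

\medskip
{\bf The Vanishing Theorem:} \emph{Let $g\geq3$ and $t_0\in T$. Near $t_0$, choose any holomorphic projections $\pi_\delta:\fS_\delta\to T$. Then near $t_0$ there is a holomorphic $(3g-4)$-form $b$, polynomial in $p$, such that}
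\[
\sum_{\delta\ \mathrm{even}}\pi_{\delta*}\Phi_\delta=d\bigl(b\,e^{\varphi(\Omega,p)}\bigr).
\]
\medskip

A holomorphic form of top degree is always locally exact, so the content of the theorem is that $b$ is polynomial in $p$. A change of projections alters the left-hand side by a term of exactly this kind. No signs are inserted in the sum, since all the $\Psi_\delta$ come from one canonical form on the connected moduli stack of even spin.

For $3\leq g\leq11$, the theorem says that the direct images of the $\Psi_\delta$ under the super period map, taken as holomorphic distributions on Siegel space, add up to zero (Corollary \ref{direct}). Consequently the even spin structures contribute zero to the type II and heterotic vacuum amplitudes in these genera, for every smooth cutoff that is a function of the super period matrix (Corollary \ref{cutoff}). For $g=3$, we obtain the pointwise vanishing of the summed chiral measure in the sense of D'Hoker and Phong.

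We know of no earlier proof of these statements for any $g\geq3$. An ansatz for the chiral measure with vanishing sum was proposed for $g=3$ in \cite{CDG}; see \cite{GSM} for its fate in higher genus. Witten \cite{W2} showed that the actual genus-three measure has a pole along the hyperelliptic locus, which the ansatz lacks. In \cite{DFS} the genus-three measure is determined up to three constants, whose values are conjectured. Felder, Kazhdan and Polishchuk \cite{FKP1} proved regularity of the superstring measure along the theta-null divisor for $g\leq11$, and \cite{FKP3} presents Deligne's proof of regularity for all $g$.

There are well-known physical arguments for the vanishing in all genera \cite{Mar}, \cite{Man}, \cite{W1}, and we take two ideas from the physics literature. The first is the light-cone gauge of Mandelstam, Berkovits \cite{Be}, and Aoki, D'Hoker and Phong \cite{ADP}. There the odd moduli are placed at the zeros of an abelian differential, and the ghosts are expected to cancel two of the ten dimensions. The second is the use of Riemann's identity when the odd moduli lie on a canonical divisor (cf.\ \cite{LP}). We prove what we need of both ideas directly for the super Mumford form. We also determine the relative signs of the spin structures, and we pass from the light-cone gauge, which is singular along two divisors, to a statement valid everywhere.

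We do not treat odd spin structures, for which $\hat\Omega$ is undefined. Nor do we study the boundary of the compactified supermoduli space. In particular, we do not compare our cutoffs with cutoffs in the gluing parameters as in \cite{W1}. For $g\geq12$ we prove the chiral statement, but no statement about the integral.

This paper is organized as follows. In Chapter 2, we recall the super Mumford form and the classical results that we use. In Chapter 3, we construct coordinates on $\fS_\delta$ by sewing and compute the chiral amplitude in them. In Chapter 4, we carry out the sum over spin structures in these coordinates. In Chapter 5, we prove the Vanishing Theorem and its corollaries.

\bigskip
\begin{center}{\bf Notational conventions}\end{center}

\noindent $g\geq3$: the genus. We put $m=3g-3$ and $N=2g-2$.

\noindent $K$: the canonical bundle of a curve $C$.

\noindent $\fa_j,\fb_j$: the symplectic basis of $H_1(C,\mathbb Z)$ given by the marking.

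\noindent $\nu_x$, for $x\in\C^g$: the holomorphic differential with $\fa$-periods $x$.

\noindent $\vartheta[\delta](z)$: the theta function with characteristic $\delta$. We put $\vartheta_\delta=\vartheta[\delta](0)$.

\noindent $T^\circ\subset T$: the dense open set where $\vartheta_\delta\neq0$ for all even $\delta$.

\noindent $H\subset T$: the hyperelliptic locus, a submanifold of codimension $g-2$.

\medskip\noindent
In a null basis of $\C^{10}$ we write $p=(x_0,\dots,x_4,y_0,\dots,y_4)$ with $x_\alpha,y_\alpha\in\C^g$, so that $\varphi=2\pi i\sum_{\alpha=0}^4x_\alpha^t\,\Omega\, y_\alpha$.

\chapter{An introduction to the super Mumford form and the chiral amplitude}

In this chapter we collect background material. Section 2.1 lists classical facts about curves. Sections 2.2 and 2.3 define $\hat\Omega_\delta$ and $\Psi_\delta$. Section 2.4 describes the effect of a change of projection.

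\section{Curves and theta functions}

A spin structure is a line bundle $\delta$ with an isomorphism $\delta^{\otimes2}\cong K$. We identify it with its half-integer characteristic. We write $\dd(M)=\det R\Gamma(C,M)$. For (C1)--(C3) see \cite{Fa}, \cite{Mu}; for (C4) see \cite{ACGH}, \cite{Fa}; for (C5) see \cite{HM}, \cite{DM}.

\medskip\noindent
{\bf (C1)} The Bergman kernel $B(z,w)\sim dz\,dw/(z-w)^2$ has zero $\fa$-periods. Its $\fb_j$-period is $2\pi i$ times the $j$-th normalized differential. If $\vartheta_\delta\neq0$, then $H^0(\delta)=0$ and $\delta$ has a Szeg\H{o} kernel $S(z,w)\sim\sqrt{dz}\sqrt{dw}/(z-w)$.

Let $q_a$ be distinct points with local coordinates $z_a$, and let $\tilde q_a\in\C^g$ be lifts of their Abel images. Then each even $\delta$ has frames $\sqrt{dz_a}$ in which Fay's formula holds: for disjoint index sets with $|I|=|J|$,
\[
\det\bigl(S(q_a,q_b)\bigr)_{a\in I,\,b\in J}=E_{I,J}\,\frac{\vartheta[\delta](z_{I,J})}{\vartheta_\delta},\qquad
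z_{I,J}=\sum_{a\in I}\tilde q_a-\sum_{b\in J}\tilde q_b .
\]
Here $E_{I,J}\neq0$ is a ratio of prime forms, independent of $\delta$.

\medskip\noindent
{\bf (C2)} Let $\ell$ be a vector of the period lattice. There are signs $\epsilon_\delta$, depending only on $\delta$ and the integer coordinates of $\ell$, such that
\[
\sum_{\text{all }\delta}\epsilon_\delta\prod_{\alpha=1}^4\vartheta[\delta](z_\alpha)=0
\quad\text{whenever}\quad
\vartheta[0]\bigl(\tfrac12(z_1+z_2+z_3+z_4+\ell)\bigr)=0 .
\]
This is Riemann's quartic formula with $z_1$ replaced by $z_1+\ell$.

\medskip\noindent
{\bf (C3)} Let $k_0$ be the vector of Riemann constants. Then $2k_0$ is the Abel image of $K$, and $\vartheta[0]$ vanishes at $D-k_0$ for every effective divisor $D$ of degree $g-1$. The canonical section $s_\delta$ of $\dd(\delta)^{-1}$ has the same divisor on $T$ as $\vartheta_\delta$. On a hyperelliptic curve of genus at least $3$, some but not all even theta constants vanish.

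\medskip\noindent
{\bf (C4)} Under $T^*_tT=H^0(K^2)$, the covector $x^t\,d\Omega\, y$ is a fixed nonzero multiple of $\nu_x\nu_y$. These products span $H^0(K^2)$ if $C$ is not hyperelliptic. If $C$ is hyperelliptic, they span the invariant part, which has dimension $2g-1$ and is the cotangent space of $H$.

\medskip\noindent
{\bf (C5)} A holomorphic function on $T$ invariant under the level-two mapping class group is constant. Indeed, for $g\geq3$ the boundary of the moduli space in its Satake compactification has codimension at least two. The ratios $\vartheta_\delta^8/\vartheta_{\delta'}^8$ are invariant under this group. The full mapping class group acts doubly transitively on the even spin structures.

\section{Super-Riemann surfaces and their periods}

Let $X$ be a family of $N=1$ super-Riemann surfaces over a base with structure sheaf $R$. Cohomology will always mean direct image to the base. Let $\omega$ be the relative Berezinian, and let $L=\Pi\omega$ be the same line bundle with even parity. The sheaf $\cT$ of superconformal vector fields is isomorphic to $L^{-2}$. The split surface attached to $(C,\delta)$ has
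\[
\cO=\cO_C\oplus\Pi\delta,\qquad \cT=K^{-1}\oplus\Pi\delta^{-1}.
\]
The supermanifold $\fS_\delta$ has dimension $m|N$ and reduced space $T$. It carries a universal family, whose Kodaira--Spencer map identifies its tangent sheaf with $H^1(\cT)$ (see \cite{LR}, \cite{O}).

Suppose $\vartheta_\delta\neq0$. Then $H^0(\cO)=R$. The module $H^1(\cO)$ is free of rank $g|0$, and a basis $\beta_1,\dots,\beta_g$ is given by the classes in $H^1(C,\mathbb Z)$ with zero $\fa$-periods and unit $\fb$-periods. Hence for each $x\in\C^g$ there is a multivalued holomorphic function on $X$ with $\fa$-periods $x$, unique up to a constant. Its $\fb$-periods are $\hat\Omega_\delta x$. This defines the \emph{super period matrix}.

\section{The super Mumford form}

Write $\cB(\cF)=\Ber R\Gamma(X,\cF)$. This line is functorial for $R$-linear isomorphisms of sheaves and multiplicative in exact sequences. On $\fS_\delta$, the line $\cB(\cT)$ is the Berezinian sheaf. Where $\vartheta_\delta\neq0$, the line $\cB(\cO)$ has the frame
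\[
e=1\otimes(\beta_1\wedge\dots\wedge\beta_g)^{-1}.
\]

We recall Voronov's construction (\cite{V}; see also \cite{RSV}, \cite{FKP2}). Let $D$ be an effective relative Cartier divisor. Multiplication by a unit on $\cO_D$ has Berezinian $1$, because $\theta\cO_D$ and $\cO_D/\theta\cO_D$ are isomorphic with opposite parities. So $\Ber(M|_D)\cong\Ber(\cO_D)$ canonically for each even line bundle $M$.

Multiplication by a meromorphic section $s$ of $L$, with nonzero reduction on each fiber, therefore identifies all the lines $\cB(L^{j+1})\otimes\cB(L^j)^{-1}$ with one another. Serre duality gives $\cB(L)=\cB(\omega)^{-1}\cong\cB(\cO)^{-1}$. Together these give the \emph{super Mumford isomorphism}
\[
\mu:\cB(\cO)^{5}\longrightarrow\cB(L^{-2})=\cB(\cT).
\]
Voronov's theorem states that $\mu$ is independent of $s$. It is thus natural for isomorphisms of families and for base change.

The theorem is often stated for $s$ with simple zeros and poles. The general case follows by continuity. Write $s=s_1/s_2$ with $s_1,s_2$ sections of sufficiently ample bundles, and let $s_1,s_2$ vary. Their zeros are simple and disjoint on a dense open subset of the smooth parameter space.

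We set $\Psi_\delta=\mu(e^5)$.

\section{Change of projection}

A \emph{projection} is a holomorphic retraction $\pi$ of an open subset of $\fS_\delta$ onto its reduced space. We write $\pi_*$ for Berezin integration along the fibers. Let $(t,\zeta)$ be coordinates with $\pi(t,\zeta)=t$. Any other projection has the form $\pi'=t+\eta$ with $\eta$ even and nilpotent. For $\Phi=\phi\,[dt|d\zeta]$, the change of variables formula \cite{Ro} is the finite sum
\begin{equation}\label{change}
\pi'_*\Phi=\sum_\gamma\frac{(-1)^{|\gamma|}}{\gamma!}\,\partial_t^\gamma\Bigl(\int\eta^\gamma\phi\,d\zeta\Bigr)dt .
\end{equation}

Let $\cK^q$ be the sheaf of holomorphic $q$-forms on $T$ with coefficients polynomial in $p$, and put
\[
\nabla=d+d\varphi\wedge,\qquad \cN=\cK^m/\nabla\cK^{m-1}.
\]
The matrix $\hat\Omega_\delta-\Omega\circ\pi$ has even nilpotent entries, and a product of $g$ such entries is zero. Hence $\pi_*\Phi_\delta=a_\delta\, e^{\varphi(\Omega,p)}$, where $a_\delta$ is polynomial in $p$ of degree at most $2g-2$. By (\ref{change}), the class of $a_\delta$ in $\cN$ does not depend on $\pi$. If $\pi'$ depends holomorphically on a parameter, so does the primitive supplied by (\ref{change}). The Vanishing Theorem states that $\sum_\delta a_\delta=0$ in $\cN$.

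\chapter{An algebraic study of sewing at $2g-2$ points}

In this chapter $\delta$ is a fixed even spin structure. In Section 3.1, we define the sewn surfaces. In Section 3.2, we show that the super Mumford isomorphism is insensitive to the sewing. In Section 3.3, we compute the frame $e$ and the super period matrix. In Section 3.4, we sew at the zeros of an abelian differential and obtain an exact formula for $\Psi_\delta$.

\section{The sewn surfaces}

Let $U\subset T$ be a small open set. Over $U$, choose disjoint marked points $q_1,\dots,q_N$, with local coordinates $z_a$ and frames $\theta_a$ of $\delta$ such that $\theta_a^{\otimes2}=dz_a$. Put $Z=\sum q_a$. Let $R=\cO_U[\zeta_1,\dots,\zeta_N]$ with the $\zeta_a$ odd, and let $X_0$ be the split family over $R$.

Define $X_\zeta$ by removing each $q_a$ and gluing in a superdisc with coordinates
\begin{equation}\label{glue}
(z_a',\theta_a')=\Bigl(z_a+\frac{\theta_a\zeta_a}{z_a},\ \theta_a+\frac{\zeta_a}{z_a}\Bigr).
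\end{equation}
This is the superconformal transformation $\exp(-\zeta_aG_{-3/2})$ in the notation of \cite{B}. Up to the sign of the parameter, it amounts to sewing in the supersphere with one tube $(\mathbf 0,M(\zeta_a,3/2))$ of \cite[Section 4.4]{B}.

Write a function near $q_a$ as $\sum_k(z_a^kf_k+\theta_az_a^k\psi_k)$. Substitution of (\ref{glue}) shows that it is regular on $X_\zeta$ if and only if it has at most a simple pole and
\begin{equation}\label{regcond}
f_{-1}=\zeta_a\psi_0,\qquad \psi_{-1}=\zeta_af_1 .
\end{equation}

At $\zeta=0$, the Kodaira--Spencer class of $\partial/\partial\zeta_a$ is represented by a simple pole at $q_a$ in $\delta^{-1}$. These classes form a basis of $H^1(\delta^{-1})$ exactly when
\begin{equation}\label{slice}
H^0(\delta^{-1}(Z))=0 .
\end{equation}
In that case $(t,\zeta)$ are coordinates on $\fS_\delta$, and $(t,\zeta)\mapsto t$ is a projection. On any given curve, (\ref{slice}) holds for general $Z$.

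\section{Locality}

The even part of $\cO_U[\zeta_a]$ is $\cO_U$. So a line $M$ defined over $\cO_U[\zeta_a]$ has a unique even isomorphism with $(M/\zeta_aM)\otimes\cO_U[\zeta_a]$ that is the identity modulo $\zeta_a$. By uniqueness, these isomorphisms commute with tensor products and with all even isomorphisms defined over $\cO_U[\zeta_a]$. We call such lines and isomorphisms \emph{local at $a$}.

Let $\cF_0$ be a line bundle on $X_0$ that does not depend on $\zeta$. By a \emph{local modification} of $\cF_0$ we mean a sheaf of $R$-modules $\cF\subset\cF_0(kZ)$, for some $k$, that equals $\cF_0$ away from $Z$, and such that the stalk $Q_a$ of $\cF_0(kZ)/\cF$ at $q_a$ is finite, free and defined over $\cO_U[\zeta_a]$. The sheaves $L^j$ of $X_\zeta$ are examples. We have
\[
\cB(\cF)=\cB(\cF_0(kZ))\otimes\bigotimes_a\Ber(Q_a)^{-1}.
\]
The first factor does not depend on $\zeta$, and the others are local. This gives an isomorphism
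\[
\iota:\cB(\cF)\longrightarrow\cB(\cF|_{\zeta=0})\otimes R .
\]
The same $\iota$ is obtained from any $\zeta$-independent sheaf that contains $\cF$ with finite free quotient, or is so contained in it. Note that $\iota$ is defined and holomorphic also where $\vartheta_\delta=0$.

\begin{prop}\label{local}
The following isomorphisms commute with $\iota$.

(i) The isomorphism $\cB(\cF)\cong\cB(\cF')\otimes\Ber(\cF/\cF')$, for local modifications $\cF'\subset\cF$ with finite free quotient.

(ii) The isomorphism induced by a $\zeta$-independent $R$-linear bijection of sheaves of meromorphic sections that carries one local modification onto another.

(iii) Serre duality $\cB(\omega)\cong\cB(\cO)$ on $X_\zeta$.

(iv) The super Mumford isomorphism of $X_\zeta$.
\end{prop}

\begin{proof}
It suffices to write each isomorphism as a tensor product of a $\zeta$-independent isomorphism and local ones.

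For (i), embed $\cF$ and $\cF'$ in a common $\zeta$-independent sheaf. What remains is an exact sequence of finite quotients at each $q_a$, together with $\zeta$-independent terms away from $Z$. For (ii), use a $\zeta$-independent ambient sheaf and its image.

For (iii), the residue pairing is invariant under superconformal changes of coordinates, so it does not depend on $\zeta$. Under it, the sequence $0\to\cO_{X_\zeta}\to\cO_{X_0}(Z)\to\bigoplus Q_a\to0$ is dual to $0\to\omega_{X_0}(-Z)\to\omega_{X_\zeta}\to\bigoplus Q_a^*\to0$. Hence Serre duality on $X_\zeta$ is the product of Serre duality for $\cO_{X_0}(Z)$ and the dualities of the $Q_a$.

For (iv), choose a meromorphic section $s$ of $\delta$ with no zero or pole on $Z$, and regard it as a $\zeta$-independent section of $L$ on $X_0$. It is also a meromorphic section of $L$ on $X_\zeta$, with nilpotent polar parts at the $q_a$. Its divisor there is a $\zeta$-independent divisor away from $Z$, plus one divisor at each $q_a$ defined over $\cO_U[\zeta_a]$. Construct $\mu$ from this $s$. The steps are multiplication by $s$, the exact sequences of its divisor, the isomorphisms $\Ber(M|_D)\cong\Ber(\cO_D)$, and Serre duality. The third of these is local at each $q_a$ and $\zeta$-independent elsewhere. The others are covered by (i)--(iii).
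\end{proof}

\section{The super period matrix and the frame $e$}

Assume $\vartheta_\delta\neq0$. Define $N\times N$ matrices by
\[
\sB_{ab}=B(q_a,q_b),\qquad \sS_{ab}=S(q_a,q_b),\qquad \sA_{ab}=-\zeta_a\sS_{ab}\zeta_b .
\]
They are evaluated in the chosen frames, and on the diagonal we take constant terms of Laurent expansions. The entries of $\sA$ are even and nilpotent. Put
\[
\Delta=\det(1-\sA\sB)^{-1},\qquad w(x)=\bigl((\nu_x/dz_a)(q_a)\bigr)_{a}\in\C^N .
\]
The second formula below goes back to \cite{DP1}.

\begin{prop}\label{formulas}
Let $e_\zeta$ and $e_0$ be the frames $e$ of $X_\zeta$ and $X_0$. Then $\iota(e_\zeta)=\Delta\, e_0$, and
\[
y^t(\hat\Omega_\delta-\Omega)x=2\pi i\;w(y)^t(1-\sA\sB)^{-1}\sA\,w(x).
\]
\end{prop}

\begin{proof}
Let $E$ be the $R$-module of multivalued functions $f+\theta\psi$ on $X_0$, modulo constants, with at most simple poles on $Z$ and zero $\fa$-periods. It is free of rank $N|N$, with the residues $\xi_a=f_{-1}$ and $\eta_a=\psi_{-1}$ as coordinates:
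\[
df=-\sum_bB(\cdot,q_b)\xi_b,\qquad \psi=\sum_bS(\cdot,q_b)\eta_b .
\]
Write $\zeta$ also for the diagonal matrix with entries $\zeta_a$. The conditions (\ref{regcond}) are the components of the map
\[
l:E\to R^{N|N},\qquad l(\xi,\eta)=(\xi-\zeta\sS\eta,\ \eta+\zeta\sB\xi).
\]
Its Berezinian is $\det(1+\zeta\sS\zeta\sB)=\Delta^{-1}$.

The constant $1$ and the classes $\beta_j$ define a map $R\oplus R^g[-1]\to R\Gamma(X_\zeta,\cO)$. Its cone is acyclic, and $e_\zeta$ is the canonical element of the Berezinian of this cone. The cone of the corresponding map to $R\Gamma(X_0,\cO(Z))$ is $E$, in degree zero. So the exact sequence defined by (\ref{regcond}) identifies the first cone with $[E\xrightarrow{l}R^{N|N}]$. The basis of $R^{N|N}$ is local, so $\iota$ is the identity on $\Ber E\otimes\Ber(R^{N|N})^{-1}$. The canonical element of this line is $\Ber(l)^{-1}$ times its value at $\zeta=0$. This proves the first formula.

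The function on $X_\zeta$ with $\fa$-periods $x$ is $\int\nu_x$ plus an element $(\xi,\eta)$ of $E$. By (\ref{regcond}), $\xi=\zeta\sS\eta$ and $\eta=\zeta(w(x)-\sB\xi)$. Hence $\xi=-(1-\sA\sB)^{-1}\sA\,w(x)$. By (C1), the $\fb$-periods of the added element, paired with $y$, give $-2\pi i\,w(y)^t\xi$.
\end{proof}

\begin{lem}\label{wick}
For $u,v\in\C^N$,
\[
\Delta\,\exp\bigl(u^t(1-\sA\sB)^{-1}\sA v\bigr)=\sum_{I,J}h_{I,J}\,\det\sS_{I,J}\;\zeta_I\zeta_J .
\]
The sum is over disjoint subsets of $\{1,\dots,N\}$ with $|I|=|J|$. The $h_{I,J}$ are universal polynomials in $u$, $v$ and the entries of $\sB$.
\end{lem}

\begin{proof}
Let $\mathcal D=\sum_{a,b}\sB_{ba}\,\partial_{v_b}\partial_{u_a}$ and $\sA_s=(1-s\sA\sB)^{-1}\sA$. We have $\partial_s\sA_s=\sA_s\sB\sA_s$. So the function $G_s=\det(1-s\sA\sB)^{-1}\exp(u^t\sA_sv)$, which is a polynomial in $s,u,v$, satisfies
\[
\partial_sG_s=\bigl(\operatorname{tr}\sA_s\sB+u^t\sA_s\sB\sA_sv\bigr)G_s=\mathcal DG_s .
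\]
Thus the left-hand side is $e^{\mathcal D}\exp(u^t\sA v)$. Since the $\zeta_a$ anticommute,
\[
\exp(u^t\sA v)=\sum_{I,J}\pm\,u_Iv_J\det\sS_{I,J}\,\zeta_I\zeta_J,
\]
with signs depending only on $I$ and $J$. Now apply $e^{\mathcal D}$.
\end{proof}

The next proposition is a chiral form of the regularity theorems of \cite{FKP1} and \cite{FKP3}.

\begin{prop}\label{regular}
The chiral amplitude $\Phi_\delta$ is holomorphic on all of $\fS_\delta$. In particular, $a_\delta$ defines a section of $\cN$ on all of $T$.
\end{prop}

\begin{proof}
Near a given point choose $Z$ satisfying (\ref{slice}). By (C3), $e_0$ is $\vartheta_\delta$ times a holomorphic frame. The maps $\mu$ and $\iota$ are holomorphic isomorphisms. So Proposition \ref{formulas} shows that $\Psi_\delta$ is $\vartheta_\delta^5\Delta^5$ times a holomorphic section.

Apply Lemma \ref{wick} with $u=2\pi i\,w(y_\alpha)$ and $v=2\pi i\,w(x_\alpha)$, for $\alpha=0,\dots,4$. It shows that $\Delta^5e^{\varphi(\hat\Omega_\delta,p)-\varphi(\Omega,p)}$ is a holomorphic combination of products of five minors of $\sS$. By (C1), $\vartheta_\delta$ times each minor is holomorphic.
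\end{proof}

\section{Sewing at the zeros of an abelian differential}

Fix $n\in\C^g$. Let $U\subset T^\circ$ be a small open set on which $\nu=\nu_n$ has simple zeros. Take these zeros as the points $q_a$, and choose $z_a$ with $\nu=z_a\,dz_a$. Then $\delta^{-1}(Z)\cong\delta$, so (\ref{slice}) holds for every even $\delta$. We write $\pi^n_\delta$ for the resulting projection.

Let $\rho$ be the multivalued primitive of $\nu$. Choose a branch of it at each $q_a$, let $r_a=\rho(q_a)$, and normalize $r_N=0$. The $\fb$-periods $B_1,\dots,B_g$ of $\nu$, together with $r_1,\dots,r_{N-1}$, are coordinates $t$ on $U$. These are the usual period coordinates of abelian differentials, with the $\fa$-periods held fixed. They do not depend on $\delta$.

\begin{thm}\label{lightcone}
In the coordinates $(t,\zeta)$ we have
\[
\Psi_\delta=F_\delta(t)\,\Delta^4\,[dt|d\zeta],
\]
where $F_\delta$ does not depend on $\zeta$. Moreover $\hat\Omega_\delta\, n=\Omega\, n$.
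\end{thm}

\begin{proof}
The last statement follows from Proposition \ref{formulas}, since $w(n)=0$.

By (\ref{glue}), the $\zeta$-independent function $\rho$ is regular on $X_\zeta$. Near $q_a$,
\begin{equation}\label{rho}
\rho=r_a+\tfrac12z_a'^{\,2}+\zeta_a\theta_a' .
\end{equation}
Define an $R$-linear map of sheaves $\lambda:\cT\to\cO$ by $\lambda(v)=v(\rho)$. On $X_0$ it is multiplication by $\nu$ on $K^{-1}$, and by a nonzero constant times $\nu$ on $\delta^{-1}$. So on $X_\zeta$ it is bijective away from $Z$. By Nakayama's lemma it is injective at $q_a$, and its cokernel there is free with basis $1,\theta_a'$. Let $Q$ be the sum of these cokernels. We obtain an exact sequence
\begin{equation}\label{les}
0\to R\to Q\to H^1(\cT)\to H^1(\cO)\to0 .
\end{equation}
With the given basis of $Q$, it yields an isomorphism $\lambda_*:\cB(\cO)\to\cB(\cT)$. We claim that
\begin{equation}\label{claim}
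\lambda_*(e_\zeta)=\pm[dt|d\zeta].
\end{equation}

Cover $X_\zeta$ by the discs $(z_a',\theta_a')$ and by flat charts, in which the even coordinate is a branch of $\rho$ and the odd one is a square root of $\nu$. Let $\rho_i$ be the chosen branch on the $i$-th chart. For a coordinate vector field $\partial$ on the base, let $\partial_i$ be its lift annihilating the coordinates of that chart. The Kodaira--Spencer class of $\partial$ is given by the cocycle $\partial_i-\partial_j$, and
\[
\lambda(\partial_i-\partial_j)=\partial_i\rho_i-\partial_j\rho_j-\partial(\rho_i-\rho_j).
\]
Here $\rho_i-\rho_j$ is a period of $\nu$. Also $\partial_i\rho_i$ is zero on a flat chart, and by (\ref{rho}) it is $\partial r_a+(\partial\zeta_a)\theta_a'$ on the $a$-th disc.

It follows that the class of $\partial/\partial B_j$ maps to $\pm\beta_j$ in $H^1(\cO)$. For $\partial=\partial/\partial r_a$ or $\partial/\partial\zeta_a$, the periods are constant. The class of $\partial$ is then, up to sign, the image of the basis vector $1$ or $\theta_a'$ of $Q$ at $q_a$. Finally, $1\in R$ maps to the sum of the vectors $1$ at all the $q_a$. So the bases are adapted to (\ref{les}), and (\ref{claim}) follows.

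On meromorphic sections, $\lambda$ is a bijection that does not depend on $\zeta$, and the basis of $Q$ is local. By Proposition \ref{local}, both $\lambda_*$ and $\mu$ commute with $\iota$. Proposition \ref{formulas} now gives
\[
\frac{\Psi_\delta}{[dt|d\zeta]}=\pm\frac{\mu(e_\zeta^5)}{\lambda_*(e_\zeta)}=\pm\,\Delta^4\,\frac{\mu(e_0^5)}{\lambda_*(e_0)} . \qedhere
\]
\end{proof}

\begin{rema}
The factor $\Delta^5$ in $\mu(e_\zeta^5)$ is the contribution of ten dimensions. Equation (\ref{claim}) removes one power of $\Delta$. This is the exact form of the cancellation between the ghosts and the two light-cone directions.
\end{rema}

\chapter{The sum over spin structures}

In this chapter we keep the setting of Section 3.4 and let $\delta$ vary. In Section 4.1, we determine $F_\delta$ up to constants. In Section 4.2, we find one linear relation from Riemann's identity, and we use the mapping class group to show that it is the relation we need.

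\section{The dependence on the spin structure}

\begin{prop}\label{ratio}
For even $\delta,\delta'$ there is a constant $\kappa\neq0$, independent of $t$ and $n$, with
\[
(F_\delta/F_{\delta'})^2=\kappa\,\vartheta_\delta^8/\vartheta_{\delta'}^8 .
\]
\end{prop}

\begin{proof}
On the split family, $\cB(\cO)=\dd(\cO_C)\otimes\dd(\delta)^{-1}$ and $e_0=e_C\otimes s_\delta$, where $e_C$ does not involve $\delta$. Likewise $\lambda_*=\lambda'\otimes\lambda_\delta$, where $\lambda'$ does not involve $\delta$. Up to a universal constant, the map $\lambda_\delta:\dd(\delta)^{-1}\to\dd(\delta^{-1})^{-1}$ is defined by the sequence
\[
0\to\delta^{-1}\xrightarrow{\ \nu\ }\delta\to\delta|_Z\to0
\]
and the frame $\theta_1\wedge\dots\wedge\theta_N$ of $\det(\delta|_Z)$. Thus
\begin{equation}\label{Fratio}
\Bigl(\frac{F_\delta}{F_{\delta'}}\Bigr)^2=
\frac{\mu(e_C^5s_\delta^5)^2}{\mu(e_C^5s_{\delta'}^5)^2}\cdot\frac{\lambda_{\delta'}(s_{\delta'})^2}{\lambda_\delta(s_\delta)^2}.
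\end{equation}

The frames enter (\ref{Fratio}) only through the isomorphism $\det(\delta|_Z)^2\cong\det(\delta'|_Z)^2$ that matches their squares. Since $\theta_a^{\otimes2}=dz_a$ for both spin structures, this isomorphism is induced by $\delta^2\cong K\cong\delta'^2$ and the norm isomorphism $\det(M|_Z)\cong\operatorname{Nm}_Z(M)\otimes\det\cO_Z$. In this form it is defined for every $\nu\neq0$, with or without multiple zeros.

So for a fixed curve in $T^\circ$, (\ref{Fratio}) is a nowhere vanishing holomorphic function of $\nu\in H^0(K)\setminus\{0\}$. Rescaling $\nu$ multiplies $\lambda_\delta$ and $\lambda_{\delta'}$ by the same factor. Hence the function descends to projective space and is constant in $\nu$.

The frame $e_C$ cancels from (\ref{Fratio}). The ratio therefore depends only on the isomorphism class of $(C,\delta,\delta')$, and it is invariant under the level-two mapping class group. The maps $\mu$ and $\lambda_\delta$ are isomorphisms on all of $T$, so by (C3) the ratio has the same divisor as $\vartheta_\delta^8/\vartheta_{\delta'}^8$. Now apply (C5).
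\end{proof}

\section{Riemann's identity and the relative signs}

A \emph{pattern} is an ordered partition of $\{1,\dots,N\}$ into eight sets $I_1,J_1,\dots,I_4,J_4$, possibly empty, with $|I_\alpha|=|J_\alpha|$. For each pattern put
\[
\cW_\delta=F_\delta\prod_{\alpha=1}^4\det\sS^\delta_{I_\alpha,J_\alpha},
\]
where $\sS^\delta$ is the Szeg\H{o} matrix of $\delta$. Replacing $\theta_a$ by $-\theta_a$ changes the sign of $F_\delta$ and of the product. So $\cW_\delta$ does not depend on these choices. Changing the marking, the coordinates $t$ or $z_a$, or the order of the $q_a$ relabels the patterns and multiplies all the $\cW_\delta$ of a pattern by a common factor.

\begin{prop}\label{sum}
For every pattern, $\sum_{\delta\ \mathrm{even}}\cW_\delta=0$.
\end{prop}

\begin{proof}
The pairs $(t,n)$ with $t\in T^\circ$ and $\nu_n$ having simple zeros form a connected manifold. Let $\mathcal R$ be the space of constant vectors $(c_\delta)$, indexed by the even spin structures, such that $\sum c_\delta\cW_\delta=0$ for all patterns at all these pairs. By analytic continuation it suffices to check this on an open set. By the naturality of $\mu$ and the remarks above, $\mathcal R$ is stable under the mapping class group. The action is doubly transitive, so $\mathcal R$ is one of four subspaces: zero, the line of constant vectors, the hyperplane $\sum c_\delta=0$, or the whole space.

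We first show that $\mathcal R\neq0$. Choose lifts $\tilde q_a$ locally and use the frames of (C1). By Proposition \ref{ratio}, there are local constants $\kappa_\delta\neq0$ such that $F_\delta/(\kappa_\delta\vartheta_\delta^4)$ is independent of $\delta$. By Fay's formula, $\cW_\delta$ is then a factor independent of $\delta$ times
\[
\kappa_\delta\prod_{\alpha=1}^4\vartheta[\delta](z_\alpha),\qquad z_\alpha=z_{I_\alpha,J_\alpha}.
\]
Since $Z$ is a canonical divisor, $\sum_a\tilde q_a=2k_0+\ell$ for a lattice vector $\ell$, the same for all patterns. Put $I=\bigcup I_\alpha$. Then $|I|=g-1$ and
\[
\tfrac12(z_1+z_2+z_3+z_4+\ell)=\sum_{a\in I}\tilde q_a-k_0 .
\]
By (C3) and (C2), $\sum_{\text{all }\delta}\epsilon_\delta\prod_\alpha\vartheta[\delta](z_\alpha)=0$. Interchanging $I_1$ and $J_1$ gives the same identity with $-z_1$ in place of $z_1$. When the two identities are added, the odd characteristics cancel. Hence $(\epsilon_\delta/\kappa_\delta)\in\mathcal R$.

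We next show that $\mathcal R$ does not contain the hyperplane. If it did, $\cW_\delta$ would be independent of $\delta$. Take a pattern with $I_1\cup J_1=\{1,\dots,N\}$. Then, with $\kappa$ as in Proposition \ref{ratio},
\[
\kappa\,\vartheta_\delta^6\,\vartheta[\delta](z_1)^2=\vartheta_{\delta'}^6\,\vartheta[\delta'](z_1)^2 .
\]
Fix the curve, and let $\nu$ tend to the square of a nonzero section of an odd spin structure. The zeros of $\nu$ collide in groups of even size. Divide each group equally between $I_1$ and $J_1$. Then $z_1$ tends to zero in the Jacobian, and we get $\kappa\vartheta_\delta^8=\vartheta_{\delta'}^8$. This would hold on all of $T$ and for all pairs $\delta,\delta'$, contradicting the last sentence of (C3).

So $\mathcal R$ is the line of constant vectors.
\end{proof}

\begin{thm}\label{pointwise}
Suppose $t\in T^\circ$ and $\nu_n$ has simple zeros. For all loop momenta $p$ with $x_0\in\C n$,
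\[
\sum_{\delta\ \mathrm{even}}(\pi^n_\delta)_*\Phi_\delta=0 .
\]
\end{thm}

\begin{proof}
We have $w(x_0)=0$. By Theorem \ref{lightcone} and Proposition \ref{formulas},
\[
\Phi_\delta=F_\delta\,e^{\varphi(\Omega,p)}\prod_{\alpha=1}^4\Bigl(\Delta\exp\bigl(u_\alpha^t(1-\sA\sB)^{-1}\sA v_\alpha\bigr)\Bigr)[dt|d\zeta],
\]
where $u_\alpha=2\pi i\,w(y_\alpha)$ and $v_\alpha=2\pi i\,w(x_\alpha)$. By Lemma \ref{wick}, the coefficient of $\zeta_1\cdots\zeta_N$ is a sum over patterns of $\cW_\delta$ times coefficients independent of $\delta$. Apply Proposition \ref{sum}.
\end{proof}

\chapter{An analytic study of the total derivative}

The projections of Theorem \ref{pointwise} depend on the momenta. They degenerate when zeros of $\nu_n$ collide and when a theta constant vanishes. In this chapter we show that these degenerations leave no trace in $\cN$. In Section 5.1, we study the critical points of $\varphi$. In Section 5.2, we prove the Vanishing Theorem. In Section 5.3, we derive its consequences for $g\leq11$.

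\section{The critical variety}

Let $V\subset T\times\C^{10g}$ be the analytic subspace defined by the $m$ components of $d\varphi$, where $d$ acts on $T$ only. By (C4), its equation is
\[
\sum_{\alpha=0}^4\nu_{x_\alpha}\nu_{y_\alpha}=0\quad\text{in }H^0(K^2).
\]
Each $\xi\in H^1(K^{-1})=H^0(K^2)^*$ defines a symmetric bilinear form on $H^0(K)$. Let $\Sigma_r$ be the set of pairs $(t,\xi)$ for which this form has rank $r$.

\begin{lem}\label{rank}
For $r\geq1$ we have $\dim\Sigma_r\leq m+5r-1$.
\end{lem}

\begin{proof}
Fix $t$. Let $\xi$ be a smooth point of the fiber of $\Sigma_r$, and let $W\subset H^0(K)$ be its kernel, of dimension $k=g-r$. A tangent vector to the fiber at $\xi$ annihilates the span $W^2$ of products of elements of $W$. So the fiber has dimension at most $m-\dim W^2$. By Hopf's lemma \cite[Chapter III]{ACGH}, $\dim W^2\geq2k-1$. The fiber therefore has dimension at most $g+2r-2$.

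The curves having an involution form a locus of dimension at most $2g-1$. They contribute at most $m+2r\leq m+5r-1$. If $3r\geq g-1$, then $g+2r-2\leq5r-1$ for every curve.

Suppose then that $C$ has no involution and $3r\leq g-2$. Then $k-1>(2g-2)/3$. The image of the map $C\to\mathbb P^{k-1}$ defined by $W$ has degree at least $k-1$. So this map has degree less than $3$, and it is birational. The linear series is special, so by Clifford's theorem the image has degree at least $2k-2$. Castelnuovo's lemma \cite[Chapter III]{ACGH} shows that a general hyperplane section imposes at least $2k-3$ conditions on quadrics. Thus $\dim W^2\geq k+(2k-3)$, and the fiber has dimension at most $3r\leq5r-1$.
\end{proof}

Let $V^\circ$ be the set of smooth points of $V$ at which $t\in T^\circ$ and $\nu_{x_0}$ has simple zeros.

\begin{prop}\label{ci}
(i) The space $V$ has pure dimension $10g$. Thus the components of $d\varphi$ form a regular sequence.

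(ii) Over $T\setminus H$, the space $V$ is reduced and $V^\circ$ is dense in it.

(iii) The $2g-1$ components of $d(\varphi|_H)$ form a regular sequence on $H\times\C^{10g}$.
\end{prop}

\begin{proof}
For fixed $(t,x_0,\dots,x_4)$, the equation of $V$ is linear in $(y_0,\dots,y_4)$. Its solution space has dimension $5g-m+j$. Here $j$ is the dimension of the space of $\xi$ whose kernel contains all five $\nu_{x_\alpha}$.

Where $j=0$, the space $V$ is a vector bundle over an open subset of $T\times\C^{5g}$. This part is smooth of dimension $10g$, and $V^\circ$ meets it in a dense subset.

Let $Y$ be the set of $(t,x_0,\dots,x_4,\xi)$ with $\xi\neq0$ and all $\nu_{x_\alpha}$ in its kernel. By Lemma \ref{rank}, the part of $Y$ where $\xi$ has rank $r\geq1$ has dimension at most
\[
(m+5r-1)+5(g-r)=m+5g-1 .
\]
By (C4), rank zero occurs only over $H$. That part has dimension $(2g-1)+(g-2)+5g=m+5g$.

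The locus in $T\times\C^{5g}$ with a given $j\geq1$ has dimension at most $\dim Y-j$. So the part of $V$ over it has dimension at most $\dim Y+5g-m$. This is at most $10g-1$ over $T\setminus H$, and at most $10g$ over $H$.

Every component of $V$ has dimension at least $10g$, which proves (i). It also proves the density in (ii). A complete intersection that is generically reduced is reduced, which completes (ii).

By (C4), the zero set of $d(\varphi|_H)$ is the part of $V$ over $H$. Its dimension is at most $10g=\dim(H\times\C^{10g})-(2g-1)$. This proves (iii).
\end{proof}

Filter $\cK^\bullet$ by degree in $p$. The leading part of $\nabla$ is the Koszul differential $d\varphi\wedge$, which is exact below the top degree by Proposition \ref{ci}. Induction on the degree gives the following.

\begin{cor}\label{exact}
The complex $(\cK^\bullet,\nabla)$ is exact below degree $m$. This remains true after inverting a holomorphic function on $T$. The analogous complex on $H$ is exact below degree $2g-1$. If $a\in\nabla\cK^{m-1}$ has degree at most $k$ in $p$, then $a=\nabla b$ with $b$ of degree at most $k-2$.
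\end{cor}

\section{Proof of the Vanishing Theorem}

Let $\mathcal A\in\Gamma(T,\cN)$ be the class of $\sum_\delta a_\delta$.

\begin{lem}\label{symbol}
Let $a=a_0+\dots+a_k$ represent $\mathcal A$ on an open set, with $a_j$ homogeneous of degree $j$ in $p$. Then $a_k$ vanishes on $V^\circ$.
\end{lem}

\begin{proof}
Fix a point of $V^\circ$, and let $(t,p)$ vary near it. Let $s$ be a scalar variable. Apply Theorem \ref{pointwise} with $n=x_0$ to the momenta $sp$. The projections $\pi^n_\delta$ depend holomorphically on $n$ and not on $s$. By (\ref{change}),
\[
a(t,sp)=\nabla_s b,\qquad \nabla_s=d+s^2d\varphi\wedge,
\]
where $b$ is a polynomial in $s$ whose coefficients are $(m-1)$-forms on $T$, holomorphic in $(t,p)$ near the given point.

We allow $b$ to be a Laurent polynomial. Let $b_js^j$ be its top term. If $j+2>k$, then $d\varphi\wedge b_j=0$. By Proposition \ref{ci}(i), $b_j=d\varphi\wedge c$ near the point. Replacing $b$ by $b-\nabla_s(s^{j-2}c)$ lowers $j$ and does not change $\nabla_sb$. After finitely many steps we have $j\leq k-2$. Then $a_k=d\varphi\wedge b_{k-2}$, which vanishes on $V$.
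\end{proof}

\begin{prop}\label{offH}
Let $u$ be a nonzero germ of a holomorphic function at $t_0\in T$ that vanishes on $H$ near $t_0$. Then $\mathcal A$ is zero in the top cohomology of $(\cK^\bullet_{t_0}[u^{-1}],\nabla)$. In particular, taking $u=1$, we have $\mathcal A=0$ on $T\setminus H$.
\end{prop}

\begin{proof}
Let $a$ be a representative with coefficients in $\cO_{T,t_0}[u^{-1}]$, and let $a_k$ be its top homogeneous part. By Lemma \ref{symbol} and Proposition \ref{ci}(ii), $a_k$ restricts to zero on the analytic space $V\setminus\{u=0\}$. By the Nullstellensatz, for some $M$ the form $u^Ma_k$ lies in the ideal of $V$ in the local ring at $(t_0,0)$.

The generators of this ideal are homogeneous quadrics in $p$. Taking homogeneous parts, we get $a_k=d\varphi\wedge c$, with $c\in\cK^{m-1}_{t_0}[u^{-1}]$ homogeneous of degree $k-2$. Then $a-\nabla c$ is a representative of lower degree. Induction on $k$ finishes the proof.
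\end{proof}

\begin{proof}[Proof of the Vanishing Theorem]
It remains to treat a point $t_0\in H$. Let $c=g-2\geq1$, and let $u_1=\dots=u_c=0$ be local equations of $H$. Let $M=\cO_{T,t_0}[p]$ with the connection $\nabla$. We have the exact \v Cech complex
\[
0\to M\to\bigoplus_iM[u_i^{-1}]\to\dots\to M[(u_1\cdots u_c)^{-1}]\to M_H\to0,
\]
where $M_H$ is the module of polar parts along $H$.

Write $\mathrm{DR}$ for the de Rham complex. By Corollary \ref{exact}, the de Rham complex of each term other than $M_H$ has cohomology only in degree $m$. Hence
\[
\ker\Bigl(\cN_{t_0}\to\bigoplus_iH^m\bigl(\mathrm{DR}\,M[u_i^{-1}]\bigr)\Bigr)\cong H^{m-c}(\mathrm{DR}\,M_H).
\]
By Proposition \ref{offH}, $\mathcal A$ lies in this kernel.

The operator $\nabla_{\partial/\partial u_1}$ is injective on $M[u_1^{-1}]/M$, with cokernel $M/u_1M$, as one sees from the order of the pole. Applying this to $u_1,\dots,u_c$ in turn gives
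\[
H^{m-c}(\mathrm{DR}\,M_H)\cong H^{m-2c}\bigl(\mathrm{DR}_H(M|_H)\bigr).
\]
Now $m-2c=g+1<2g-1$, so this group is zero by Corollary \ref{exact}. Thus $\mathcal A=0$ at $t_0$.
\end{proof}

\section{The direct image and the vacuum amplitude for $g\leq11$}

Let $P$ be a symmetric $g\times g$ matrix of variables, and put
\[
\Phi_\delta(P)=\Psi_\delta\,e^{\pi i\operatorname{tr}(P\hat\Omega_\delta)}.
\]
For a local projection, $\pi_*\Phi_\delta(P)=a_\delta(P)\,e^{\pi i\operatorname{tr}(P\Omega)}$, with $a_\delta(P)$ polynomial of degree at most $g-1$.

Let $\partial_\Omega$ be the matrix of derivations on Siegel space that acts on $e^{\pi i\operatorname{tr}(P\Omega)}$ as multiplication by $P$. By Taylor's formula, for each holomorphic function $h$ on Siegel space,
\[
\pi_*\bigl(\Psi_\delta\,h(\hat\Omega_\delta)\bigr)=\bigl(a_\delta(\partial_\Omega)h\bigr)(\Omega).
\]
This operator, taken modulo total derivatives of such operators, is the \emph{direct image} of $\Psi_\delta$ under the super period map. It is a section of the $D$-module direct image of the canonical sheaf of $T$.

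\begin{cor}\label{direct}
Let $3\leq g\leq11$. Each $a_\delta(P)$ is holomorphic, also where $\vartheta_\delta=0$. Locally on $T$ there is a holomorphic $(m-1)$-form $b(P)$, polynomial in $P$ of degree at most $g-2$, with
\[
\sum_{\delta\ \mathrm{even}}a_\delta(P)\,e^{\pi i\operatorname{tr}(P\Omega)}=d\bigl(b(P)\,e^{\pi i\operatorname{tr}(P\Omega)}\bigr).
\]
That is, the direct images of the $\Psi_\delta$ add up to zero.
\end{cor}

\begin{proof}
By the fundamental theorems of invariant theory \cite{We}, the substitution $P_{jk}=p_j\cdot p_k$ maps $\C[P]$ onto the $O(10)$-invariant polynomials in $p$. Its kernel is generated by the $11\times11$ minors. So it is injective in degrees at most $10$, and $g-1\leq10$.

The first assertion now follows from Proposition \ref{regular}. By the Vanishing Theorem and Corollary \ref{exact}, $\sum a_\delta=\nabla b$ with $b$ of degree at most $2g-4$ in $p$. Average $b$ over the compact form of $O(10)$. It becomes a polynomial in $P$ of degree at most $g-2$, and the identity holds in $\C[P]$ by injectivity.
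\end{proof}

For $g=3$, the super period map is itself a projection over $T^\circ$. With this choice $a_\delta(P)$ has degree zero. So by the last sentence of Corollary \ref{exact}, the holomorphic forms $(\hat\Omega_\delta)_*\Psi_\delta$ have sum zero at every point of $T^\circ$.

Finally we turn to integrals. Let $\phi$ be a smooth function on Siegel space, with compact support disjoint from the decomposable period matrices. Its pullback to Torelli space has compact support. For even $\delta,\delta'$, define
\[
\mathcal I_{\delta,\delta'}(\phi)=\int\Psi_\delta\,\overline{\Psi}_{\delta'}\;\phi\bigl(\hat\Omega_\delta,\overline{\hat\Omega}_{\delta'}\bigr).
\]
This is a Berezin integral over Torelli space, with the odd coordinates of $\fS_\delta$ and of $\overline{\fS}_{\delta'}$ independent. The function $\phi$ is extended to nilpotent arguments by its Taylor series.

For $g\leq11$ the integrand is smooth. Indeed, by Proposition \ref{regular} and the injectivity used above, $\Phi_\delta(P)$ is holomorphic. Its coefficients in $P$ are $\Psi_\delta$ times the monomials in the entries of $\hat\Omega_\delta$.

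\begin{cor}\label{cutoff}
Let $3\leq g\leq11$. For all such $\phi$ and all even $\delta'$, we have $\sum_\delta\mathcal I_{\delta,\delta'}(\phi)=0$.
\end{cor}

\begin{proof}
By a partition of unity on Siegel space, we may assume that the pullback of $\phi$ is supported in a disjoint union of small charts. On each chart choose projections and integrate out the odd coordinates. This gives
\[
\mathcal I_{\delta,\delta'}(\phi)=\int a_\delta(\partial_\Omega)\,\overline{a_{\delta'}(\partial_\Omega)}\,\phi .
\]
The coefficients of the second operator are antiholomorphic. So by Corollary \ref{direct}, the sum over $\delta$ is the integral of the exterior derivative of the compactly supported form $b(\partial_\Omega)\overline{a_{\delta'}(\partial_\Omega)}\phi$. It is zero by Stokes' theorem.
\end{proof}

\begin{rema}
The type II vacuum amplitude is obtained by integrating over real loop momenta, which produces the weight $\det(\operatorname{Im}\Omega)^{-5}$. Let $\chi$ be any smooth $Sp(2g,\mathbb Z)$-invariant cutoff whose support is compact modulo the group and avoids the decomposable matrices. A partition of unity for the group reduces the integral with weight $\chi\det(\operatorname{Im}\Omega)^{-5}$ to Corollary \ref{cutoff}. Thus for $3\leq g\leq11$, the even-spin contribution to the vacuum amplitude is exactly zero for each such cutoff, before any limit is taken. The proof uses nothing about $\overline\Psi_{\delta'}$ except that it is antiholomorphic, so it applies equally to the heterotic string.
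\end{rema}

\backmatter

\begin{thebibliography}{ACGH}

\bibitem[ADP]{ADP} K. Aoki, E. D'Hoker and D. H. Phong, Unitarity of closed superstring theory, {\em Nucl. Phys.} {\bf B342} (1990).

\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, {\em Geometry of Algebraic Curves I}, Springer, 1985.

\bibitem[B]{B} K. Barron, The moduli space of $N=1$ superspheres with tubes and the sewing operation, {\em Mem. Amer. Math. Soc.} {\bf 162} (2003); arXiv:math/0007038.

\bibitem[Be]{Be} N. Berkovits, Supersheet functional integration and the interacting Neveu--Schwarz string, {\em Nucl. Phys.} {\bf B304} (1988).

\bibitem[CDG]{CDG} S. Cacciatori, F. Dalla Piazza and B. van Geemen, Modular forms and three-loop superstring amplitudes, {\em Nucl. Phys.} {\bf B800} (2008).

\bibitem[CDN]{CDN} M. Corr\^ea, R. Donagi and S. Noja, Supermoduli spaces are non-projected in every genus $g\geq3$, arXiv:2610.00490.

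\bibitem[DP1]{DP1} E. D'Hoker and D. H. Phong, Conformal scalar fields and chiral splitting on super Riemann surfaces, {\em Comm. Math. Phys.} {\bf 125} (1989), 469--513.

\bibitem[DP2]{DP2} E. D'Hoker and D. H. Phong, Two-loop superstrings IV: the cosmological constant and modular forms, {\em Nucl. Phys.} {\bf B639} (2002).

\bibitem[DM]{DM} J. Dixon and B. Mortimer, {\em Permutation Groups}, Springer, 1996.

\bibitem[DW]{DW} R. Donagi and E. Witten, Supermoduli space is not projected, {\em Proc. Sympos. Pure Math.} {\bf 90} (2015), 19--71.

\bibitem[DFS]{DFS} P. Dunin-Barkowski, I. Fedorov and A. Sleptsov, RNS superstring measure for genus 3, preprint, 2025.

\bibitem[Fa]{Fa} J. Fay, {\em Theta Functions on Riemann Surfaces}, Lecture Notes in Math. {\bf 352}, Springer, 1973.

\bibitem[FKP1]{FKP1} G. Felder, D. Kazhdan and A. Polishchuk, Regularity of the superstring supermeasure and the superperiod, {\em Selecta Math.} {\bf 28} (2022).

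\bibitem[FKP2]{FKP2} G. Felder, D. Kazhdan and A. Polishchuk, The moduli space of stable supercurves, preprint, 2020.

\bibitem[FKP3]{FKP3} G. Felder, D. Kazhdan and A. Polishchuk, Superperiods and superstring measure near the boundary of the moduli space of supercurves, preprint, 2024.

\bibitem[GSM]{GSM} S. Grushevsky and R. Salvati Manni, The superstring cosmological constant and the Schottky form in genus 5, {\em Amer. J. Math.} {\bf 133} (2011).

\bibitem[HM]{HM} J. Harris and I. Morrison, {\em Moduli of Curves}, Springer, 1998.

\bibitem[LR]{LR} C. LeBrun and M. Rothstein, Moduli of super Riemann surfaces, {\em Comm. Math. Phys.} {\bf 117} (1988).

\bibitem[LP]{LP} O. Lechtenfeld and A. Parkes, On covariant multi-loop superstring amplitudes, {\em Nucl. Phys.} {\bf B332} (1990).

\bibitem[Man]{Man} S. Mandelstam, The $n$-loop string amplitude: explicit formulas, finiteness and absence of ambiguities, {\em Phys. Lett.} {\bf B277} (1992).

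\bibitem[Mar]{Mar} E. Martinec, Nonrenormalization theorems and fermionic string finiteness, {\em Phys. Lett.} {\bf B171} (1986).

\bibitem[Mu]{Mu} D. Mumford, {\em Tata Lectures on Theta I}, Birkh\"auser, 1983.

\bibitem[O]{O} N. Ott, Super Teichm\"uller space, arXiv:2610.03488.

\bibitem[RSV]{RSV} A. Rosly, A. Schwarz and A. Voronov, Superconformal geometry and string theory, {\em Comm. Math. Phys.} {\bf 120} (1989).

\bibitem[Ro]{Ro} M. Rothstein, Integration on noncompact supermanifolds, {\em Trans. Amer. Math. Soc.} {\bf 299} (1987).

\bibitem[V]{V} A. Voronov, A formula for Mumford measure in superstring theory, {\em Funct. Anal. Appl.} {\bf 22} (1988).

\bibitem[We]{We} H. Weyl, {\em The Classical Groups}, Princeton University Press, 1939.

\bibitem[W1]{W1} E. Witten, Superstring perturbation theory revisited, arXiv:1209.5461.

\bibitem[W2]{W2} E. Witten, Notes on holomorphic string and superstring measures, arXiv:1306.3621.

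\end{thebibliography}

\end{document}
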